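\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{MonThm}{Theorem}
\newtheorem{MonCoro}[MonThm]{Corollary}
\newtheorem*{SpaceFormProb}{Space Form Problem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem*{defiIntro}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Hyp}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\Iso}{\mathcal I}
\newcommand{\Ein}{\mathrm{Ein}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\U}{\mathrm U}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Mass}{\mathbf M}
\DeclareMathOperator{\tr}{tr}

\title[Space forms of finite volume]{Rigidity and non-existence of geometrically finite pseudo-Riemannian space forms of finite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
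We consider quotients of finite volume of the pseudo-Riemannian hyperbolic space $\Hyp^{p,q}$ which are geometrically finite, with or without cusps. When $q\geq 1$ and $2p\geq(5q+7)(q+3)$, we show that such a quotient exists only for $q=1$ or $3$, and that it then comes from a lattice in $\U(p/2,1)$ or $\Sp(p/4,1)\cdot\Sp(1)$. The proof uses a flow on the Riemannian symmetric space which decreases the volume of $p$-dimensional chains.
\end{abstract}

\maketitle

\section*{Introduction}

Let $p$ and $q$ be positive integers, and set $n=q+1$, $G=\SO_0(p,n)$ and $K=\SO(p)\times\SO(n)$. The model space of signature $(p,q)$ and curvature $-1$ is
\[\Hyp^{p,q}=G/\SO_0(p,q)~.\]
A \emph{quotient} of $\Hyp^{p,q}$ will mean $\Gamma\backslash\Hyp^{p,q}$, where $\Gamma$ is a torsion-free discrete subgroup of $G$ acting properly discontinuously. It is \emph{standard} if $\Gamma$ is a lattice in a reductive subgroup of $G$ acting properly and cocompactly on $\Hyp^{p,q}$. Kulkarni \cite{Kul} found such subgroups for $(p,q)=(2k,1)$ and $(4k,3)$, namely $\U(k,1)$ and $\Sp(k,1)$. Their uniform lattices give compact quotients, and their other lattices give quotients of finite volume with cusps.

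\begin{SpaceFormProb}
For which $(p,q)$ does $\Hyp^{p,q}$ have a quotient of finite volume, and when are such quotients standard?
\end{SpaceFormProb}

Kobayashi's space form conjecture \cite{Kob} predicts that compact quotients exist only in the signatures $(2k,1)$, $(4k,3)$ and $(8,7)$. The non-compact case has received much less attention (see \cite{Con}). We study it under the following finiteness condition, which is the relative Morse property of Kapovich and Leeb \cite{KL}. Denote by $\lambda_1\geq\dots\geq\lambda_n\geq0$ the components of the vector-valued distance on $G/K$.

\begin{defiIntro}
Assume $p>n$. The group $\Gamma$ is \emph{geometrically finite} if it has a cusp-uniform action on a proper geodesic hyperbolic space $\mathcal X$, and if there is an equivariant quasi-isometric embedding $f:\mathcal X\to G/K$ such that
\[\lambda_n(f(a),f(b))\geq c\,d(a,b)-c'\]
for some $c,c'>0$ and all $a,b\in\mathcal X$.
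\end{defiIntro}

Cusp-uniform means that the action is proper, has limit set $\partial\mathcal X$, and is cocompact outside an invariant family of disjoint horoballs centered at the parabolic points. This family may be empty. Lattices in $\U(k,1)$ and $\Sp(k,1)$, $k\geq 2$, are geometrically finite. So is the group of any compact quotient, by the sharpness theorem of Kassel and Tholozan \cite{KT}.

\begin{MonThm}\label{t:Main}
Assume that
\begin{equation}\label{eq:Range}
2p\geq(5q+7)(q+3)~.
\end{equation}
Let $\Gamma\backslash\Hyp^{p,q}$ be a quotient of finite volume, with $\Gamma$ geometrically finite. Then the quotient is standard. More precisely, up to finite index and conjugation in $\mathrm O(p,n)$, one of the following holds:
\begin{itemize}
\item $q=1$, $p$ is even and $\Gamma$ is a lattice in $\U(p/2,1)$;
\item $q=3$, $p$ is a multiple of $4$ and $\Gamma$ is a lattice in $\Sp(p/4,1)\cdot\Sp(1)$.
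\end{itemize}
\end{MonThm}

\begin{MonCoro}
In dimension at least $25$, a geometrically finite quotient of finite volume of anti-de Sitter space is finitely covered by a circle bundle over a complex hyperbolic manifold of finite volume. In particular, its dimension is odd.
\end{MonCoro}

This is only a partial answer to the Space Form Problem. We do not prove Kobayashi's conjecture in full, since we say nothing about the signatures where \eqref{eq:Range} fails. Nor do we treat quotients of finite volume that are not geometrically finite.

\subsection*{A flow that decreases volume}

Tholozan \cite{Tho} computed the volume of a compact quotient by integrating an invariant form on a $p$-cycle of $\Gamma\backslash G/K$. We look instead at the Riemannian volume of this cycle, which becomes a relative cycle when there are cusps.

Finiteness of the volume implies that every isotropic vector lies in exactly one of the isotropic $n$-planes forming the limit set of $\Gamma$. At a point of $G/K$, we pick an isotropic vector at random for the \emph{Lebesgue} measure, and we average the direction of the corresponding limit point. This defines a $\Gamma$-invariant vector field. Our main estimate (Theorem \ref{t:Inequality}) says that its flow does not increase $p$-dimensional volume, and decreases it strictly unless the limit set is a round sphere. Bounded cohomology prevents the cycle from shrinking or escaping into the cusps, so the limit set must be round.

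\subsection*{Relation to earlier works}

Compact quotients do not exist for $p\leq q$ (Calabi--Markus, Wolf), nor for $p$ odd (Kulkarni \cite{Kul}, Tholozan \cite{Tho}, Morita). Kassel, Morita and Tholozan \cite{KMT} proved that $p$ must be divisible by $2^{\lfloor q/2\rfloor}$, and we refer to their paper for the history. Only finitely many pairs $(p,q)$ satisfy their condition and violate \eqref{eq:Range}. One of them, $(4,2)$, was excluded by Li and Riestenberg \cite{LR}. Zeghib \cite{Zeg} conjectured that closed anti-de Sitter manifolds of dimension greater than $3$ are standard.

The idea of contracting cycles by averaging Busemann functions is due to Besson, Courtois and Gallot \cite{BCG}. It was applied to groups with cusps by Kapovich \cite{Kap}, and turned into a flow by Connell, McReynolds and Wang \cite{CMW}. These works rely on Patterson--Sullivan measures or Poincar\'e series. With the Lebesgue measure, the relevant second moments can be computed exactly. Proposition \ref{p:Fibration} uses the domains of discontinuity of Guichard and Wienhard \cite{GW}, and Section \ref{s:Cycle} uses a version of Gromov's smoothing \cite{Gro}.

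\subsection*{Organization of the paper}

Section \ref{s:Limit} describes the limit set. In Section \ref{s:Field} we define the vector field and compute its divergence along a $p$-plane, and in Section \ref{s:Inequality} we determine the sign of this divergence. Section \ref{s:Equality} analyses the points where it vanishes or nearly vanishes. Theorem \ref{t:Main} is proved in Section \ref{s:Cycle}.

\section{The limit set fibers the Einstein universe}\label{s:Limit}

From now on, $p$, $q$ and $\Gamma$ are as in Theorem \ref{t:Main}. Note that $p>n^2$.

Let $V=\R^{p,n}$, with quadratic form $Q$, so that $\Hyp^{p,q}=\{Q=-1\}$. A point $o\in G/K$ is an orthogonal splitting $V=V_+\oplus V_-$ into a positive and a negative subspace. It defines a Euclidean norm $|\cdot|_o$ on $V$. Transposes and scalar products will refer to this norm.

We identify $T_o(G/K)$ with $\mathrm{Hom}(V_-,V_+)$, with norm $|A|^2=\tr A^tA$. The geodesic directed by $A$ is $\exp(tX_A)\cdot o$, where $X_A(x,u)=(Au,A^tx)$. The space $\Iso$ of isotropic $n$-planes consists of the graphs of the linear isometries $g:V_-\to V_+$, and we identify a plane with its isometry when $o$ is fixed. Through $o\mapsto V_-$, both $G/K$ and $\Iso$ are subsets of the Grassmannian of $n$-planes. The space $\Ein$ of isotropic half-lines is identified with the product of spheres $S(V_+)\times S(V_-)$.

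The higher rank Morse lemma of Kapovich, Leeb and Porti \cite{KLP}, applied to $f$, provides a continuous equivariant map $\xi:\partial\mathcal X\to\Iso$ and a constant $R_0$ with the following properties.
\begin{itemize}
\item[$(i)$] If $a_j\in\mathcal X$ converges to $y\in\partial\mathcal X$, then $f(a_j)$ converges to $\xi(y)$.
\item[$(ii)$] If $y\neq y'$, then $\xi(y)\cap\xi(y')^\perp=0$.
\item[$(iii)$] The map $f$ sends any geodesic from $y$ to $y'$ within distance $R_0$ of the parallel set of $(\xi(y),\xi(y'))$. Every point of this parallel set satisfies $V_-\subset\xi(y)\oplus\xi(y')$.
\end{itemize}
We write $\Lambda=\xi(\partial\mathcal X)$.

\begin{prop}\label{p:Fibration}
Every $v\in\Ein$ lies in a unique plane $F(v)\in\Lambda$. The map $F$ is continuous and $\Gamma$-equivariant, and $\partial\mathcal X$ is homeomorphic to $S^{p-1}$.
\end{prop}

\begin{proof}
Suppose that $v$ lies in no plane of $\Lambda$. Among the half-lines on which $Q\leq0$, choose a compact neighborhood $\mathcal U$ of $v$ with the same property. We claim that $\gamma\mathcal U$ meets $\mathcal U$ for only finitely many $\gamma\in\Gamma$.

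Otherwise, take distinct $\gamma_j$ and $w_j\in\mathcal U$ with $\gamma_jw_j\in\mathcal U$. By $(i)$ we may assume that $\gamma_jo\to\xi(y)$, $\gamma_j^{-1}o\to\xi(y')$ and $w_j\to w$. The form $Q$ is positive on $\xi(y')^\perp\setminus\xi(y')$, so $w\notin\xi(y')^\perp$. The $n$ largest singular values of $\gamma_j$ tend to infinity and the others are at most $1$. The Cartan decomposition then shows that $\gamma_jw_j$ accumulates only in $\xi(y)$. This contradiction proves the claim.

The points of $\Hyp^{p,q}$ are the $(\sinh t\ x,\cosh t\ u)$ with $t\geq 0$ and $|x|=|u|=1$, and the volume density is $\sinh^{p-1}t\,\cosh^qt$. Hence $\mathcal U\cap\Hyp^{p,q}$ has infinite volume. By the claim, so does $\Gamma\backslash\Hyp^{p,q}$, contrary to our assumption.

Thus $F(v)$ exists. It is unique by $(ii)$, and $F$ is continuous because its graph is compact. Finally, for a fixed $u\in S(V_-)$, the map $g\mapsto gu$ is a continuous bijection from $\Lambda$ to $S(V_+)$.
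\end{proof}

\section{Averaging the limit set}\label{s:Field}

Let $o\in G/K$ and let $\mu_o$ be the uniform probability measure on $\Ein=S(V_+)\times S(V_-)$. We write $\E$ for the integral against $\mu_o$, denote the variable by $(x,u)$, and set $g=F(x,u)$. Thus $x$ and $u$ are independent uniform unit vectors, and
\begin{equation}\label{eq:Constraint}
g^tg=I~,\qquad gu=x~.
\end{equation}

\begin{defi}
The vector field $W$ on $G/K$ is given by $W(o)=\E[g]$. For a $p$-plane $P\subset T_o(G/K)$ with orthonormal basis $(A_a)$, we set
\[D(o,P)=-\sum_{a=1}^p\langle\nabla_{A_a}W,A_a\rangle~.\]
\end{defi}

The number $D(o,P)$ is the rate at which the flow of $W$ contracts the volume of $P$.

\begin{lem}\label{l:Derivative}
The field $W$ is smooth and $\Gamma$-invariant, and $W$ and $\nabla W$ are bounded. Setting $r=p+n-2$, we have
\[\langle\nabla_AW,A\rangle=-|A|^2+\E\left[\tr\big((g^tA)^2\big)+r\,\langle g,A\rangle\langle Au,x\rangle\right]~.\]
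\end{lem}

\begin{proof}
For $\zeta\in\Iso$, let $\beta_\zeta(o')$ be the logarithm of the volume, for $|\cdot|_{o'}$, of a fixed basis of $\zeta$. This is a Busemann function, defined up to a constant. Suppose $\zeta$ is the graph of $g$, and let $o_t=\exp(tX_A)\cdot o$. The quadratic form $w\mapsto\frac12|(gw,w)|^2_{o_t}$ on $V_-$ has matrix
\[I-t(g^tA+A^tg)+t^2(A^tA+g^tAA^tg)+O(t^3)~.\]
Expanding $\frac12\log\det$ gives
\[\nabla\beta_\zeta=-g~,\qquad \mathrm{Hess}\,\beta_\zeta(A,A)=|A|^2-\tr\big((g^tA)^2\big)~.\]
The group $G$ acts conformally on $\Ein$, which has dimension $r$, and
\[\frac{d\mu_{o_t}}{d\mu_o}(v)=\left(\frac{|v|_o}{|v|_{o_t}}\right)^r=1+t\,r\langle Au,x\rangle+O(t^2)~.\]
Invariance follows from the equivariance of $F$. The other assertions follow by differentiating $W(o')=-\int\nabla\beta_{F(v)}(o')\,d\mu_{o'}(v)$ under the integral sign.
\end{proof}

Fix $(o,P)$ and an orthonormal basis of $V_-$. An endomorphism $\Psi$ of $T_o(G/K)=V_+\otimes V_-$ is then an $n\times n$ matrix of blocks $\Psi_{ij}\in\mathrm{End}(V_+)$. We use the Hilbert--Schmidt norm $|\Psi|$ and write
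\[\Psi(u)=\sum_{i,j}u_iu_j\Psi_{ij}~,\qquad \tr_2\Psi=\sum_i\Psi_{ii}~.\]
Let $\pi$ be the orthogonal projection on $P$, and let $\tilde\pi$ have blocks $\tilde\pi_{ij}=\pi_{ji}$. Then $\tilde\pi$ is symmetric and
\begin{equation}\label{eq:PartialTranspose}
\langle h,\tilde\pi h\rangle=\sum_a\tr\big((h^tA_a)^2\big)
\end{equation}
for all $h$. Define
\[B=\tfrac12(\pi+\tilde\pi)-\tfrac1nI~,\qquad T=\tilde\pi+\left(1-\tfrac2n\right)I=2B+I-\pi~,\qquad \hat g=n\,\pi(x\otimes u)~.\]

\begin{prop}\label{p:Formula}
With $k=r/2n$, we have
\[D(o,P)=k\,\E|g-\hat g|^2-\E\langle g,Tg\rangle~.\]
\end{prop}

\begin{proof}
Lemma \ref{l:Derivative} gives $D=p-\E\langle g,\tilde\pi g\rangle-2k\,\E\langle g,\hat g\rangle$. The vector $x\otimes u$ has covariance $I/np$, so $\E|\hat g|^2=n=|g|^2$. Hence $2k\,\E\langle g,\hat g\rangle=r-k\,\E|g-\hat g|^2$. We conclude using $r-p=n-2=(1-\frac2n)|g|^2$.
\end{proof}

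\begin{defi}
We call $P$ a \emph{Clifford plane} if $B=0$, and we then set $S_P=\{A\in P:|A|^2=n\}$.
\end{defi}

The operator $\pi(u)=B(u)+I/n$ is the composition of the evaluation map $P\to V_+$, $A\mapsto Au$, with its adjoint. Both spaces have dimension $p$. So $P$ is a Clifford plane if and only if $|Au|^2=|A|^2/n$ for all $A\in P$ and all unit vectors $u$. In that case $S_P\subset\Iso$, and $\hat g$ is the unique element of $S_P$ sending $u$ to $x$. In particular $\hat g$ is uniformly distributed on $S_P$.

\section{The flow decreases volume}\label{s:Inequality}

The only information on $g$ used in this section is \eqref{eq:Constraint}.

\begin{theo}\label{t:Inequality}
There exists $\epsilon=\epsilon(p,q)>0$ such that, for all $(o,P)$,
\[D(o,P)\geq\epsilon\left(|B|^2+\E|g-\hat g|^2\right)~.\]
\end{theo}

\begin{lem}\label{l:Rank}
If $h\in\mathrm{Hom}(V_-,V_+)$ has rank at most $l$, then $\langle h,\tilde\pi h\rangle\leq\frac{l+1}2|h|^2$.
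\end{lem}

\begin{proof}
Let $\sigma_1,\dots,\sigma_l$ be the $l$ largest singular values of $h$. The non-zero eigenvalues of the quadratic form $A\mapsto\tr((h^tA)^2)$ are among the $\sigma_i^2$ and the $\pm\sigma_i\sigma_j$, $i<j$. By \eqref{eq:PartialTranspose}, $\langle h,\tilde\pi h\rangle$ is the trace of this form on $P$. It is thus at most $\frac12\left(\sum\sigma_i^2+(\sum\sigma_i)^2\right)\leq\frac{l+1}2|h|^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:Inequality}]
We have $gu=x$ and $\hat gu=x+nB(u)x$. Therefore
\[g=\hat g+Z+e~,\qquad\text{where } Z=-nB(u)x\otimes u\ \text{ and }\ eu=0~.\]
Set $C=\tr_2B$ and
\[a=\E|Z|^2~,\quad s^2=\E|e|^2~,\quad m^2=\E|T\hat g|^2~,\quad \gamma^2=\tfrac np|C|^2~,\]
with $s,m,\gamma\geq0$. Since $Z\perp e$, we have $\E|g-\hat g|^2=a+s^2$ and
\begin{equation}\label{eq:Expansion}
\langle g,Tg\rangle=\langle\hat g,T\hat g\rangle+2\langle Z,T\hat g\rangle+\langle Z,TZ\rangle+2\langle e,T\hat g+\tilde\pi Z\rangle+\langle e,Te\rangle~.
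\end{equation}

\emph{The first two terms.} Since $B_{ij}=B_{ji}$, the formula for the fourth moments of $u$ gives, for every endomorphism $\Psi$,
\begin{equation}\label{eq:Moments}
\E\langle B(u)x,\Psi(u)x\rangle=\frac{2\langle B,\Psi\rangle+\langle C,\tr_2\Psi\rangle}{p\,n(n+2)}~.
\end{equation}
Taking $\Psi=B$, we get
\begin{equation}\label{eq:a}
(n+2)\,a=\tfrac{2n}p|B|^2+\gamma^2~.
\end{equation}
Next, $T\hat g=2nB\pi(x\otimes u)$, so that
\begin{equation}\label{eq:m}
m^2=\tfrac{4n}p|B\pi|^2\leq2(n+2)\,a~.
\end{equation}
We have $\tr B=0$ and $\langle B,\pi\rangle=\langle B,\tilde\pi\rangle$, hence $\langle B,\pi\rangle=|B|^2$. It follows that
\[\E\langle\hat g,T\hat g\rangle=\tfrac{2n}p|B|^2=(n+2)\,a-\gamma^2~.\]
Now apply \eqref{eq:Moments} to $\Psi=B\pi$. We have $\langle B,B\pi\rangle=|B\pi|^2$ and
\[|\langle C,\tr_2(B\pi)\rangle|=|\langle C\otimes I,B\pi\rangle|\leq\sqrt n\,|C|\,|B\pi|~,\]
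which gives
\[2\,\E\langle Z,T\hat g\rangle\leq\frac{-2m^2+2\sqrt n\,\gamma m}{n+2}\leq\gamma^2-\frac{n+4}{(n+2)^2}\,m^2~.\]

\emph{The last three terms.} The maps $Z$ and $e$ have rank at most $1$ and $n-1$. By Lemma \ref{l:Rank},
\[\E\langle Z,TZ\rangle\leq\left(2-\tfrac2n\right)a~,\qquad\E\langle e,Te\rangle\leq\left(\tfrac n2+1-\tfrac2n\right)s^2~.\]
In an orthonormal basis of $V_-$ starting with $u$, the $j$-th column of $\tilde\pi Z$ is $\pi_{1j}(Zu)$. For $j\neq1$, the block $\pi_{1j}$ is also a block of $\pi-I/2$, so its operator norm is at most $1/2$. The first column of $e$ vanishes. Therefore
\[\E\langle e,T\hat g+\tilde\pi Z\rangle\leq s\left(m+\tfrac12\sqrt{(n-1)a}\right)\leq s\sqrt{\tfrac43m^2+(n-1)a}~.\]

\emph{Conclusion.} By \eqref{eq:m}, we can write $m^2=\tau a$ with $0\leq\tau\leq2(n+2)$. Set
\[\alpha=k-n-4+\tfrac2n~,\qquad\kappa=k-\tfrac n2-1+\tfrac2n~.\]
Proposition \ref{p:Formula} and the above estimates of \eqref{eq:Expansion} yield
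\begin{equation}\label{eq:Quadratic}
D\geq\left(\alpha+\frac{(n+4)\tau}{(n+2)^2}\right)a+\kappa s^2-2s\sqrt a\,\sqrt{\tfrac43\tau+n-1}~.
\end{equation}
Condition \eqref{eq:Range} is equivalent to $k\geq\frac{5n}4+\frac72$, so
\[\alpha\geq\frac{n-2}4+\frac2n~,\qquad\kappa\geq\frac{3n+10}4+\frac2n~.\]
The right-hand side of \eqref{eq:Quadratic} is a positive definite form in $(\sqrt a,s)$ as soon as
\[\Delta(\tau)=\kappa\left(\alpha+\frac{(n+4)\tau}{(n+2)^2}\right)-\frac43\tau-n+1\]
is positive. Since $\Delta$ is affine, it suffices to check the two endpoints. First,
\[\Delta(0)\geq\frac{(3n+10)(n-2)}{16}+\frac32-n+1=\frac{3n^2-12n+20}{16}>0~.\]
Second,
\begin{align*}
\Delta(2n+4)&\geq\left(\frac{3n+10}4+\frac2n\right)\left(\frac{n+6}4+\frac2n+\frac4{n+2}\right)-\frac{11n+13}3\\
&\geq\frac{(3n+10)(n+6)}{16}+5+\frac8n-\frac{11n+13}3\\
&=\frac1{48}\left(9n^2-92n+212+\frac{384}n\right)~.
\end{align*}
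The polynomial $9n^2-92n+212$ is positive at all integers except $4$, $5$ and $6$, where it is at least $-23$ while $384/n\geq64$. So $\Delta(2n+4)>0$.

By compactness of the range of $\tau$, $D$ is bounded below by a fixed positive multiple of $a+s^2$. The theorem now follows from \eqref{eq:a}.
\end{proof}

\section{Equality and near equality}\label{s:Equality}

\begin{prop}\label{p:Equality}
If $D(o,P)=0$ for some $(o,P)$, then the conclusion of Theorem \ref{t:Main} holds.
\end{prop}

\begin{proof}
By Theorem \ref{t:Inequality} and the continuity of $F$, the plane $P$ is Clifford and $g=\hat g$ everywhere. Thus $\Lambda=S_P$.

Let $L\supset\Gamma$ be the stabilizer of $\Lambda$ in $G$. Since $\Lambda$ is an algebraic set, $L$ is open in a real algebraic group. The Cartan involution at $o$ acts on $\Iso$ by $g\mapsto-g$, hence preserves $L$. So $L$ is reductive and
\[L=\{\exp X_A:A\in\mathfrak s\}\cdot L_o~,\]
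where $\mathfrak s$ is a subspace of $T_o(G/K)$ and $L_o$ is the stabilizer of $o$ in $L$.

The vector field induced by $X_A$ on $\Iso$ is $g\mapsto A-gA^tg$. If $A\in\mathfrak s$, it is tangent to $S_P$, so that
\begin{equation}\label{eq:Tangent}
A-gA^tg\in P\qquad\text{for all }g\in S_P~.
\end{equation}
The mean of $gA^tg$ over $S_P$ is $\frac np\tilde\pi A=\frac2pA-\frac np\pi A$. Since $p>2$, averaging \eqref{eq:Tangent} gives $\mathfrak s\subset P$. The orbit $L\cdot o$ therefore consists of the graphs of the maps $\tanh(t)\,g$, with $t\geq0$ and $g\in\mathfrak s\cap S_P$. It accumulates at every point of $\Lambda$, because $\Gamma\cdot o$ does. Hence $\mathfrak s=P$.

The unit sphere of the negative plane $\exp(tX_g)\cdot o$ is the set of vectors $(\sinh t\ gu,\cosh t\ u)$ with $|u|=1$. As $P$ is Clifford, these spheres are the fibers of an $L$-equivariant fibration $\Hyp^{p,q}\to L\cdot o$. So $L$ acts properly and cocompactly on $\Hyp^{p,q}$, and $\Gamma\backslash L\cdot o$ has finite volume. The quotient is standard.

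It remains to identify $L$. Polarizing \eqref{eq:Tangent}, we see that
\[A_1A_2^tA_3+A_3A_2^tA_1\in P\qquad\text{for all }A_1,A_2,A_3\in P~.\]
Fix $g_0\in S_P$. Taking $A_1=A_2=g_0$ shows that $P$ is stable under the projection $g_0g_0^t$. So $P=g_0\mathcal A\oplus P'$, where $\mathcal A\subset\mathrm{End}(V_-)$ and $P'=\{A\in P:g_0^tA=0\}$. Evaluating at a unit vector, we find $\dim\mathcal A=n$ and $\dim P'=p-n>0$.

Taking $A_1\in P'$, $A_2=g_0M$ and $A_3=g_0$ gives $P'M^t\subset P'$ for $M\in\mathcal A$. Thus $P'$ is a right module over the algebra generated by $\mathcal A^t$. Since $P'$ consists of multiples of isometries, so does this algebra. It is therefore a division algebra of dimension at most $n$, stable under transposition, and it must equal $\mathcal A$. By Frobenius' theorem, $n=2$ or $4$.

Let $\mathbb K$ be the commutant of $\mathcal A$ in $\mathrm{End}(V_-)$, a copy of the complex numbers or of the quaternions. Since $P\mathcal A=P$ and $\mathcal A$ is transitive on $V_-\setminus 0$, the formula $z\cdot Au=A(zu)$, for $z\in\mathbb K$ and $A\in P$, defines an action of $\mathbb K$ on $V_+$. This makes $V$ a Hermitian space over $\mathbb K$ of signature $(p/n,1)$, whose isotropic lines are the elements of $\Lambda$. So $L$ contains $\mathrm{SU}(p/2,1)$ or $\Sp(p/4,1)$. The symmetric space of this subgroup has dimension $p=\dim\mathfrak s$. It is thus normal in the identity component of $L$, which is its product with the unit scalars of $\mathbb K$.
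\end{proof}

The space $\Gamma\backslash G/K$ is not compact, so we also need to locate the points where $D$ is small.

\begin{prop}\label{p:NearEquality}
There exist $\delta,R>0$ such that $D(o,P)<\delta$ implies $d(o,f(\mathcal X))<R$.
\end{prop}

\begin{proof}
Assume that $D(o_j,P_j)\to0$. It is enough to bound $d(o_j,f(\mathcal X))$ along a subsequence. Choose $h_j\in G$ sending $o_j$ to a fixed point $o$. By Theorem \ref{t:Inequality}, we may assume that $h_jP_j$ converges to a Clifford plane $P$, and the law of $h_jg$ then converges to the uniform measure on $S_P$. In particular, every point of $S_P$ is a limit of points of $h_j\Lambda$.

Pick $g_0\in S_P$. Since $p>n^2$, there is $g_1\in S_P$ with $g_0^tg_1=0$. The graphs $\zeta_1,\zeta_2,\zeta_3$ of $g_0,-g_0,g_1$ are pairwise transverse and linearly independent. The three spaces $\zeta_b\oplus\zeta_c$, $b<c$, have zero intersection, so their $Q$-orthogonals span $V$.

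Choose $y_b^j\in\partial\mathcal X$ with $\zeta^j_b=h_j\xi(y_b^j)\to\zeta_b$. By hyperbolicity, some $a_j\in\mathcal X$ lies at bounded distance from the three sides of the triangle $(y^j_1,y^j_2,y^j_3)$. Set $o'_j=h_jf(a_j)$. At a point where $V_-\subset\zeta^j_b\oplus\zeta^j_c$, the squared norm coincides with $Q$ on $(\zeta^j_b\oplus\zeta^j_c)^\perp$. By $(iii)$, there is thus a constant $C_0$ such that
\[|w|^2_{o'_j}\leq C_0\,Q(w)\leq C_0|w|_o^2\qquad\text{for }w\in(\zeta^j_b\oplus\zeta^j_c)^\perp~.\]
These three subspaces converge to subspaces spanning $V$. Hence $|\cdot|_{o'_j}$ is bounded by a fixed multiple of $|\cdot|_o$ on all of $V$. This means that $d(o_j,f(a_j))=d(o,o'_j)$ is bounded.
\end{proof}

\section{The fundamental class does not shrink}\label{s:Cycle}

Let $y_1,\dots,y_l$ represent the $\Gamma$-orbits of parabolic points, with $l\geq0$, and let $\mathcal P=(\Gamma_i)$ be their stabilizers. Then $\Gamma$ is hyperbolic relative to $\mathcal P$, with Bowditch boundary $\partial\mathcal X$.

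The elements of $\Gamma_i$ have zero stable length in $\mathcal X$, hence in $G/K$, so their eigenvalues have modulus $1$. The Zariski closure of such a group is the semi-direct product of a compact group and a unipotent group (Prasad, see \cite{ZZ}). Being discrete, $\Gamma_i$ is therefore finitely generated and virtually nilpotent. By the Borel--Tits theorem, it is contained in $K_iN_i$, where $N_i$ is the unipotent radical of a proper parabolic subgroup and $K_i$ is a maximal compact subgroup of a Levi factor $L_i$.

We use two results about a torsion-free group $\Gamma$ that is hyperbolic relative to finitely generated virtually nilpotent subgroups.
\begin{itemize}
\item The pair $(\Gamma,\mathcal P)$ has finite classifying spaces \cite{Dah}. If its Bowditch boundary is $S^{p-1}$, it is a Poincar\'e duality pair of dimension $p$ \cite{BM,MW}.
\item Every class of $H^p(\Gamma,\mathcal P;\R)$, $p\geq2$, has a bounded representative \cite{Min,Fra}.
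\end{itemize}
Passing to a subgroup of index at most $2$, which does not change $W$, we thus have a class $[\Gamma]\in H_p(\Gamma,\mathcal P;\R)$ and a bounded relative cocycle $c$ with $\langle c,[\Gamma]\rangle=1$.

We represent $[\Gamma]$ by pairs $(z,b)$. Here $b=(b_i)$ is a family of smooth $(p-1)$-cycles of the manifolds $\Gamma_i\backslash G/K$, and $z$ is a smooth $p$-chain of $\Gamma\backslash G/K$ whose boundary is the sum of the images of the $b_i$. The \emph{mass} $\Mass$ of a chain is the sum of the parametrized volumes of its simplices, weighted by the absolute values of the coefficients.

\begin{lem}\label{l:SmallBoundary}
There exists $M_0$ such that $[\Gamma]$ has representatives $(z,b)$ with $\Mass(z)\leq M_0$ and $\Mass(b)$ arbitrarily small.
\end{lem}

\begin{proof}
Choose $o_i$ fixed by $K_i$ such that $L_i\cdot o_i$ is totally geodesic. Then $G/K\simeq N_i\times(L_i\cdot o_i)$, and contracting the second factor along geodesics is $K_iN_i$-equivariant. We may thus start from a representative in which $b_i$ lies in $\Gamma_i\backslash N_i\cdot o_i$.

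Let $(a_t)$ be a central one-parameter subgroup of $L_i$ such that $\mathrm{Ad}(a_{-t})$ contracts the Lie algebra of $N_i$ for $t>0$. The homotopy $\nu\cdot o_i\mapsto\nu a_t\cdot o_i$, $\nu\in N_i$, is $\Gamma_i$-equivariant, has bounded speed, and contracts lengths exponentially. It shrinks the mass of $b_i$ to zero and sweeps out chains of bounded mass, which we add to $z$.
\end{proof}

Let $\delta$ and $R$ be given by Proposition \ref{p:NearEquality}. Shrink the invariant family of horoballs $(\mathcal H_y)$ of $\mathcal X$ so that the sets $f(\mathcal H_y)$ are more than $2R+10$ apart. Let $\Theta\subset G/K$ be the set of points at distance at least $R$ from all the $f(\mathcal H_y)$. We denote by $\Mass_\Theta$ the part of the mass that lies in $\Gamma\backslash\Theta$.

\begin{lem}\label{l:LowerBound}
There exists $m_0>0$ such that $\Mass_\Theta(z)+\Mass(b)\geq m_0$ for every representative $(z,b)$ of $[\Gamma]$.
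\end{lem}

\begin{proof}
Let $\mathcal E=\{1,\dots,l\}\times\Gamma$, or $\mathcal E=\{1\}\times\Gamma$ if $l=0$. In the homogeneous description of relative cohomology \cite{Fra}, $c$ is a bounded invariant cocycle on $\mathcal E^{p+1}$ that vanishes on tuples contained in a single set $\{i\}\times\gamma\Gamma_i$.

Let $\mathcal V$ be the union of $\mathcal E$ and of the set of parabolic points. Since $\Gamma_i$ is amenable, we can associate to each $\gamma y_i$, equivariantly, a mean on $\{i\}\times\gamma\Gamma_i$. Applying these means one variable at a time and then alternating, we obtain a bounded invariant alternating cocycle on $\mathcal V^{p+1}$, still denoted by $c$. It restricts to the same relative class on $\mathcal E$ and vanishes on tuples contained in $(\{i\}\times\Gamma_i)\cup\{y_i\}$. We extend it multilinearly to $\ell^1(\mathcal V)$.

We now build an equivariant $C^1$ map $\phi$, with bounded derivative, from $G/K$ to the probability measures in $\ell^1(\mathcal V)$. Fix $o_0$. Let $\phi_0(o)$ give to $(1,\gamma)$ a mass proportional to
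\[\Big(\sum_j\cosh2\lambda_j(o,\gamma o_0)\Big)^{-N}~,\]
with $N$ large enough for the sum over $\gamma$ to converge. These weights are smooth and their logarithms have uniformly bounded gradient, so $d\phi_0$ is bounded. Choose an equivariant family of smooth functions $\chi_y:G/K\to[0,1]$ with bounded gradient, equal to $1$ on the $(R+1)$-neighborhood of $f(\mathcal H_y)$ and supported in its $(R+4)$-neighborhood. Set
\[\phi=\Big(1-\sum_y\chi_y\Big)\phi_0+\sum_y\chi_y\,\mathbf 1_y~.\]

Define differential forms by
\begin{align*}
\Omega(A_1,\dots,A_p)&=p!\ c(\phi,d\phi A_1,\dots,d\phi A_p)~,\\
\eta_i(A_2,\dots,A_p)&=(p-1)!\ c(\mathbf 1_{y_i},\phi,d\phi A_2,\dots,d\phi A_p)~.
\end{align*}
They are bounded, and invariant under $\Gamma$ and $\Gamma_i$ respectively. The vectors $d\phi A$ have total mass zero. By the cocycle relation, the first argument of $c$ in $\Omega$ can therefore be replaced by any fixed probability measure. Hence $\Omega$ is closed and $d\eta_i=\Omega$.

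We claim that
\[\int_z\Omega-\sum_i\int_{b_i}\eta_i=\langle c,[\Gamma]\rangle=1~.\]
Indeed, these forms are pulled back from the convex set of probability measures on $\mathcal V$. By Stokes' formula and a linear homotopy, we may replace the image of $(z,b)$ in this set by a simplicial representative of $[\Gamma]$ with vertices in $\mathcal E$, the vertices of $b_i$ being in $\{i\}\times\Gamma_i$. The integral of $\Omega$ on an affine simplex is the value of $c$ on its vertices, and the integrals of $\eta_i$ vanish. This proves the claim.

Finally, $\phi$ is locally constant outside $\Theta$, so $\Omega$ vanishes there. The lemma follows from the boundedness of $\Omega$ and of the $\eta_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:Main}]
By Theorem \ref{t:Inequality} and Proposition \ref{p:Equality}, it suffices to rule out that $D>0$ everywhere. Assume that this is the case.

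If $o\in\Theta$ and $D(o,P)<\delta$, then Proposition \ref{p:NearEquality} places $o$ within distance $R$ of $f(\mathcal X\setminus\bigcup\mathcal H_y)$. These points lie in a compact set modulo $\Gamma$. Since $D$ is continuous and positive, there is $\delta_0>0$ such that $D\geq\delta_0$ over $\Theta$.

Let $(\Phi_t)$ be the flow of $W$. By Lemma \ref{l:Derivative}, it is complete, commutes with $\Gamma$, and $\Phi_t$ is $e^{C_1t}$-Lipschitz for some $C_1$ and all $t\geq0$. Fix $t_0>0$. By Lemma \ref{l:SmallBoundary}, we can choose $(z,b)$ with $\Mass(z)\leq M_0$ and $\Mass(\Phi_tb)\leq m_0/2$ for $0\leq t\leq t_0$. The pair $(\Phi_tz,\Phi_tb)$ still represents $[\Gamma]$. The first variation formula and Lemma \ref{l:LowerBound} give, on $[0,t_0]$,
\[\frac d{dt}\Mass(\Phi_tz)\leq-\delta_0\,\Mass_\Theta(\Phi_tz)\leq-\frac{\delta_0m_0}2~.\]
Thus $M_0\geq\delta_0m_0t_0/2$, which is absurd for $t_0$ large.
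\end{proof}

\begin{thebibliography}{99}
\bibitem{BCG} G. Besson, G. Courtois, S. Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. 5 (1995).
\bibitem{BM} M. Bestvina, G. Mess, \emph{The boundary of negatively curved groups}, J. Amer. Math. Soc. 4 (1991).
\bibitem{CMW} C. Connell, D. B. McReynolds, S. Wang, \emph{The natural flow and the critical exponent}, preprint (2023).
\bibitem{Con} D. Constantine, \emph{Compact Clifford--Klein forms -- geometry, topology and dynamics}, arXiv:1307.2183.
\bibitem{Dah} F. Dahmani, \emph{Classifying spaces and boundaries for relatively hyperbolic groups}, Proc. London Math. Soc. 86 (2003).
\bibitem{Fra} F. Franceschini, \emph{A characterization of relatively hyperbolic groups via bounded cohomology}, Groups Geom. Dyn. 12 (2018).
\bibitem{Gro} M. Gromov, \emph{Volume and bounded cohomology}, Publ. Math. IH\'ES 56 (1982).
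\bibitem{GW} O. Guichard, A. Wienhard, \emph{Anosov representations: domains of discontinuity and applications}, Invent. Math. 190 (2012).
\bibitem{Kap} M. Kapovich, \emph{Homological dimension and critical exponent of Kleinian groups}, Geom. Funct. Anal. 18 (2009).
\bibitem{KL} M. Kapovich, B. Leeb, \emph{Relativizing characterizations of Anosov subgroups, I}, Groups Geom. Dyn. 17 (2023).
\bibitem{KLP} M. Kapovich, B. Leeb, J. Porti, \emph{A Morse lemma for quasigeodesics in symmetric spaces and euclidean buildings}, Geom. Topol. 22 (2018).
\bibitem{KMT} F. Kassel, Y. Morita, N. Tholozan, \emph{Compact quotients of homogeneous spaces and homotopy theory of sphere bundles}, arXiv:2601.05857.
\bibitem{KT} F. Kassel, N. Tholozan, \emph{Sharpness of proper and cocompact actions on reductive homogeneous spaces}, arXiv:2410.08179.
\bibitem{Kob} T. Kobayashi, \emph{Discontinuous groups for non-Riemannian homogeneous spaces}, in Mathematics Unlimited -- 2001 and Beyond, Springer (2001).
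\bibitem{Kul} R. Kulkarni, \emph{Proper actions and pseudo-Riemannian space forms}, Adv. Math. 40 (1981).
\bibitem{LR} K. Li, J. M. Riestenberg, \emph{Non-existence of compact quotients of $\mathbf H^{4,2}$}, arXiv:2612.23241.
\bibitem{MW} J. F. Manning, O. Wang, \emph{Cohomology and the Bowditch boundary}, Michigan Math. J. 69 (2020).
\bibitem{Min} I. Mineyev, \emph{Straightening and bounded cohomology of hyperbolic groups}, Geom. Funct. Anal. 11 (2001).
\bibitem{Tho} N. Tholozan, \emph{Volume and non-existence of compact Clifford--Klein forms}, arXiv:1511.09448.
\bibitem{Zeg} A. Zeghib, \emph{On closed anti de Sitter spacetimes}, Math. Ann. 310 (1998).
\bibitem{ZZ} F. Zhu, A. Zimmer, \emph{Relatively Anosov representations via flows I: theory}, arXiv:2207.14737.
\end{thebibliography}

\end{document}
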